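\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\sn}{\mathsf n}

\title{Surface tension selection of Saffman--Taylor fingers\\ for a fluid in a porous medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the steady fingers of an incompressible fluid in a porous medium which lies on top of a dry region and is driven by gravity and capillarity. They coincide with the Saffman--Taylor fingers of a Hele-Shaw channel. Without surface tension there is a finger of every relative width $\lambda\in(0,1)$. We prove that such a finger is a limit of symmetric fingers with vanishing surface tension if and only if $\lambda\ge1/2$. We also locate the widths. Let $\beta$ be the inverse Bond number. Among widths bounded away from zero, the smallest exceeds $1/2$ by a quantity of exact order $\beta^{2/3}$. The larger ones obey the rule $(2\lambda-1)^{3/4}(\lambda\beta)^{-1/2}=n+4/7+o(1)$, and every large integer $n$ in the allowed range occurs. These laws were predicted by formal asymptotics in the 1980s. Our results apply to all symmetric fingers, with no assumption on their shape, and the proofs use no numerical input.
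\end{abstract}

{\small\tableofcontents}

\section{Introduction}

When a fluid in a porous medium lies above a dry region, gravity destabilizes the interface and capillarity resists. In a periodic cell of length $2\pi L$ the competition is measured by
\[
\beta=\frac{\gamma}{\rho G L^2},
\]
where $\gamma$ is the surface tension, $\rho$ the density and $G$ the gravitational acceleration. Gancedo, Granero-Belinch\'on and Scrobogna \cite{GGS} asked whether this Rayleigh--Taylor instability produces fingers or drops. They proved that for $\beta>1$ small perturbations of a layer under a ceiling produce neither. Here we consider the opposite regime $\beta\ll1$, for a deep layer, and we ask which fingers exist.

This is the selection problem of Saffman and Taylor \cite{ST}. Neglecting surface tension, they found the travelling profiles
\begin{equation}\label{eq:ST}
x=-2(1-\lambda)\log\cos\frac{y}{2\lambda},\qquad |y|<\pi\lambda,
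\end{equation}
one for each $\lambda\in(0,1)$. In their experiments, however, the finger never filled much less than half of the channel, and its width approached one half as capillarity became weak. No finite order of perturbation theory distinguishes $\lambda=1/2$, because the obstruction is exponentially small. In this paper we prove that surface tension removes the profiles with $\lambda<1/2$ and no others, and we prove the quantization rule for the remaining widths.

\subsection{Some prior results}

The Cauchy problem with surface tension is locally well posed \cite{ES,N}, and small data give global solutions in stable configurations \cite{GGS,DK}. The nonlinear instability of the flat interface and periodic finger-shaped equilibria are studied in \cite{GHS,EM}.

McLean and Saffman \cite{MS} derived an integro-differential system for travelling fingers with surface tension and computed one branch of solutions. Vanden-Broeck \cite{VB} found many more, by allowing a corner at the tip and locating numerically the widths at which it disappears. A formal explanation through asymptotics beyond all orders was given in \cite{CDHPP,HL,Sh} and developed in \cite{CHDPP,T,Ch}. It predicts the law $\lambda-1/2\sim\beta^{2/3}$ and the quantization rule \eqref{eq:rule} below. The constant $4/7$ in that rule is due to Combescot, Hakim, Dombre, Pomeau and Pumir \cite{CHDPP}.

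The closest rigorous results are those of Xie and Tanveer. In \cite{XT} they consider $\lambda\ge1/2$ close to $1/2$ and analytic perturbations of \eqref{eq:ST}. They show that fingers exist precisely when the Stokes constant of a nonlinear ODE vanishes, and for the zeros of this constant they rely on earlier numerical and formal computations. The analogous theory for kinetic undercooling \cite{X} is conditional in the same way. In \cite{TX} they exclude each fixed $\lambda<1/2$ for small surface tension, among fingers that are assumed to be close to \eqref{eq:ST}. An existence result which does not address selection is due to Su \cite{Su}.

Compared with these works, we assume no closeness to \eqref{eq:ST}, we use no computed Stokes constant, and we treat all limiting widths in $(0,1)$, including the transition at $1/2$.

\subsection{The Eulerian formulation}

As in \cite{GGS}, we choose coordinates in which gravity points along $\mathbf e_2$, but we remove the ceiling to $x_2=-\infty$. The one-phase Muskat problem is then
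\begin{equation}\label{eq:Muskat}
\left\{\begin{aligned}
&\frac{\mu}{\kappa}\mathbf u=-\nabla p+G\rho\,\mathbf e_2,\qquad \operatorname{div}\mathbf u=0&&\text{in }\Omega(t),\\
&V_{\mathbf n}=\mathbf u\cdot\mathbf n,\qquad p=-\gamma\cK&&\text{on }\Gamma(t).
\end{aligned}\right.
\end{equation}
Here $\mu$ is the viscosity, $\kappa$ the permeability and $V_{\mathbf n}$ the normal velocity of the interface. The curvature $\cK$ is positive where the dry region is convex. The solution is $2\pi L$-periodic in $x_1$ and the fluid is at rest as $x_2\to-\infty$.

We look for a dry finger of width $2\pi L\lambda$ which penetrates the fluid at constant speed $U_f$. Between consecutive fingers the fluid falls freely, with speed $U_g=\kappa\rho G/\mu$. Conservation of mass gives $\lambda U_f=(1-\lambda)U_g$.

\subsection{Nondimensionalization}

We move with the finger, set $(x,y)=(x_2,x_1)/L$, and measure velocities in units of $U_f+U_g=U_g/\lambda$. The relative velocity is a gradient $\nabla\Phi$, and \eqref{eq:Muskat} becomes
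\begin{equation}\label{eq:finger}
\left\{\begin{aligned}
&\Delta\Phi=0&&\text{in }\Omega,\\
&\partial_{\mathbf n}\Phi=0&&\text{on }\Gamma\text{ and on }|y|=\pi,\\
&\Phi-x=\sigma\cK&&\text{on }\Gamma,\\
&\nabla\Phi\to(1-\lambda,0)\ \text{ as }x\to-\infty,&&\nabla\Phi\to(1,0)\ \text{ as }x\to+\infty,
\end{aligned}\right.
\qquad \sigma=\lambda\beta .
\end{equation}
The same system describes a finger in a Hele-Shaw channel. The surface tension parameter of \cite{MS} is $\sigma/(1-\lambda)^2$.

\begin{definition}
A \emph{finger of width $\lambda\in(0,1)$} is a smooth simple curve $\Gamma\subset\{|y|<\pi\}$, symmetric about $y=0$, together with a solution $\Phi$ of \eqref{eq:finger} which is even in $y$ and smooth in $\overline\Omega$. Here $\Omega$ is the part of the strip on the side $x\to-\infty$ of $\Gamma$. Along both ends of $\Gamma$ we require that $x\to+\infty$, $|y|\to\pi\lambda$ and $\cK\to0$, and that the tangent becomes parallel to the $x$-axis.
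\end{definition}

We do not assume that $\Gamma$ is convex or a graph.

\subsection{Methodology}

The first step is global. An energy identity gives $|\cK|\le3\sigma^{-1/2}$ for every finger. It also bounds the Dirichlet integral of the square root of the complex velocity by exactly its value for \eqref{eq:ST}. Together, these facts force every finger to be close to \eqref{eq:ST} when $\sigma$ is small. The same estimates hold for a relaxed problem with a corner at the tip, which we solve by a fixed point index. Allowing a corner is the idea of Vanden-Broeck \cite{VB}.

In the second step we determine the sign of the exponentially small corner angle. As in \cite{CHDPP,T}, following the method of Kruskal and Segur \cite{KS}, the boundary condition is read as a second order ODE and continued into the fluid up to a turning point. We do this with the exact velocity field as coefficient, so no asymptotic expansion of the finger is needed. Near the turning point the ODE converges to an inner equation. We show that its Stokes constant is not zero, by a positivity argument for the inverse Laplace transform. Analytic continuation and sign conditions were used for a similar purpose, in a local model of crystal growth, by Amick and McLeod \cite{AM}.

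\subsection{Notation}

We write $\ell=1-\lambda$, $z=x+iy$ and $S=\{\zeta=\xi+i\eta:\ 0<\eta<\pi\}$. The line $\eta=\pi$ is called the \emph{wall}, the negative real half-line the \emph{axis}, the positive one the \emph{interface}, and the origin the \emph{tip}. When we work with a sequence of solutions we omit its index. Then $o(1)$ denotes a quantity tending to zero along the sequence, and $c,C$ are positive constants independent of the index.

\subsection{Results}

\begin{theorem}\label{thm:select}
Let $\lambda_*\in(0,1)$.
\begin{enumerate}
\item If $\lambda_*<1/2$, there is no sequence of fingers with $\beta\to0$ and $\lambda\to\lambda_*$.
\item If $\lambda_*\ge1/2$, there is for each small $\beta$ a finger of width $\lambda_\beta$, with $\lambda_\beta\to\lambda_*$ as $\beta\to0$. After translation, these fingers converge locally in $C^1$ to the profile \eqref{eq:ST} of width $\lambda_*$.
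\end{enumerate}
\end{theorem}

This follows from a quantitative description of the widths. For $\lambda\ge1/2$ let
\[
\sn(\lambda,\beta)=\frac{(2\lambda-1)^{3/4}}{\sqrt{\lambda\beta}},
\]
which is strictly increasing in $\lambda$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. For all $\delta,\varepsilon\in(0,1/4]$ there are $\beta_0>0$ and $n_0\in\mathbb N$ such that, for $0<\beta<\beta_0$:
\begin{enumerate}
\item No finger has width in $[\delta,\frac12+c_0\beta^{2/3}]$.
\item Every finger with $\frac12\le\lambda\le1-\delta$ and $\sn(\lambda,\beta)\ge n_0$ satisfies, for some integer $n$,
\begin{equation}\label{eq:rule}
\Big|\,\frac{(2\lambda-1)^{3/4}}{\sqrt{\lambda\beta}}-n-\frac47\,\Big|<\varepsilon .
\end{equation}
\item For every integer $n$ with $n_0\le n\le\sn(1-\delta,\beta)-1$ there is a finger whose width satisfies \eqref{eq:rule}.
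\end{enumerate}
\end{theorem}

Thus there are at least $(1-o(1))\beta^{-1/2}$ different fingers as $\beta\to0$. In the original variables we obtain the following.

\begin{cor}\label{cor:dim}
There are absolute constants $0<c<C$ with the following property. Let $\delta\in(0,1/4]$, and let $\gamma/(\rho GL^2)$ be small enough depending on $\delta$. Then \eqref{eq:Muskat} has travelling fingers of width at least $\delta$, and the infimum $\lambda_{\min}$ of their widths satisfies
\[
c\Big(\frac{\gamma}{\rho GL^2}\Big)^{2/3}\le\lambda_{\min}-\frac12\le C\Big(\frac{\gamma}{\rho GL^2}\Big)^{2/3}.
\]
All of them travel more slowly than the free fall speed $\kappa\rho G/\mu$.
\end{cor}

The theorems concern steady symmetric fingers. They do not exclude fingers whose width tends to zero with $\beta$, and they assert neither uniqueness for a given $n$ nor stability.

The rest of the paper has the following plan.
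\begin{itemize}
\item In Section \ref{sec:fixed} we write the problem in the strip $S$.
\item In Section \ref{sec:apriori} we prove the global a priori estimates, construct solutions with a corner, and study the limit $\sigma\to0$.
\item In Section \ref{sec:complex} we continue the interface equation into the fluid and find the sign of the corner angle.
\item In Section \ref{sec:proof} we prove the results above.
\end{itemize}

\section{Reformulation of \eqref{eq:finger} in a fixed domain}\label{sec:fixed}

Given a bounded function $\theta$ on $[0,\infty)$, define for $\zeta\in S$
\begin{equation}\label{eq:Z}
Z'(\zeta)=\exp\Big(\frac1\pi\int_0^\infty\frac{\theta(t)\,e^\zeta}{e^t-e^\zeta}\,dt\Big),\qquad u=\frac{\ell}{Z'}=q\,e^{-i\theta}.
\end{equation}
Here $q=|u|$, and $\theta$ also denotes the bounded harmonic extension of $\theta$ which vanishes on the axis and the wall. Let $Z=x+iy$ be a primitive which is real on the axis. It is defined up to a real constant, and $y=\pi$ on the wall. Put $\phi=\ell\xi-x$. On the interface the arclength is $ds=|Z'|\,d\xi=\ell\,d\xi/q$, so
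\begin{equation}\label{eq:phis}
\phi_s=q-\cos\theta .
\end{equation}

For a finger, the complex potential $\Phi+i\Psi$ maps $\Omega\cap\{y>0\}$ conformally onto $\ell S$. After adding the same constant to $x$ and $\Phi$, it maps the tip to $0$. Its inverse is $\ell\zeta\mapsto Z(\zeta)$, where $\theta$ is the tangent angle of $\Gamma$, and $u$ is the complex velocity. Since $\cK=-\theta_s$, on the interface we have
\begin{equation}\label{eq:dyn}
\sigma\theta_s=-\phi,\qquad\text{and hence}\qquad\sigma\theta_{ss}=\cos\theta-q .
\end{equation}
Moreover $\theta(0)=\pi/2$, and $\theta\to0$, $\phi\to0$ and $u\to1$ as $\xi\to+\infty$. This is the formulation of \cite{MS}.

The variable $\omega=\sqrt{1-e^\zeta}$ maps $S$ onto the fourth quadrant. The axis goes to $(0,1)$, the wall to $(1,\infty)$, and $\xi=-\infty$ to $\omega=1$. By reflection, $u$ is holomorphic in $\Re\omega>0$, and $u=\ell$ at $\omega=1$.

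We use the subscript $0$ for the profile \eqref{eq:ST} of width $\lambda$, and we denote its angle by $\vartheta$. Then
\begin{equation}\label{eq:ST2}
Z_0'=\ell+\frac\lambda\omega,\qquad 1-2u_0=\frac{\lambda-\ell\omega}{\lambda+\ell\omega}.
\end{equation}
On the interface $\phi_0=0$ and $q_0=\cos\vartheta$, and $\vartheta$ decreases from $\pi/2$ to $0$.

\begin{lemma}\label{lem:green}
Let $\theta\in W^{1,p}_{\rm loc}([0,\infty))$ be bounded, with $p>1$ and $0\le\theta(0)<\pi$. Put $Q(\xi)=\int_0^\pi q\,d\eta$. Then for $\xi>0$
\begin{equation}\label{eq:green}
Q'(\xi)=\iint_{\xi'<\xi}q|\nabla\theta|^2+\int_0^\xi q\,d\theta .
\end{equation}
\end{lemma}

\begin{proof}
The Cauchy--Riemann equations give
\begin{equation}\label{eq:CR}
q_\xi=-q\theta_\eta,\qquad q_\eta=q\theta_\xi,\qquad \Delta q=q|\nabla\theta|^2 .
\end{equation}
The function $u$ is $(1-e^\zeta)^{\theta(0)/\pi}$ times a nonvanishing function whose derivative is locally in the Hardy class $H^p$. Since $\theta(0)\ge0$, $u'$ is locally in the Hardy class $H^1$. We may therefore integrate $\Delta q$ over $\{\xi'<\xi,\ \eta>\eta_0\}$ and let $\eta_0\to0$.
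\end{proof}

We set
\[
A=\iint_Sq|\nabla\theta|^2=4\iint_S\big|(\sqrt u)'\big|^2 .
\]
When $A$ is finite, we also set
\begin{equation}\label{eq:I}
I(\xi)=A+\int_0^\xi q\,d\theta=\iint_{\xi'>\xi}q|\nabla\theta|^2+Q'(\xi).
\end{equation}
The map $(q_0,\vartheta)$ has Jacobian of modulus $q_0|\nabla\vartheta|^2$, and it sends $S$ bijectively onto $\{0<\theta<\pi/2,\ 0<q<\cos\theta\}$. Hence
\begin{equation}\label{eq:A0}
A_0=1,\qquad I_0=\sin\vartheta .
\end{equation}

\section{A priori estimates}\label{sec:apriori}

\subsection{Energy estimates}

We prove the estimates simultaneously for fingers and for a truncated problem, which we now define. Let $\theta_-=-\pi/8$, $\theta_+=5\pi/8$ and $N\ge1$. Let $K_N$ be the set of continuous functions $\theta:[0,N]\to[\theta_-,\theta_+]$ with $\theta(N)=0$, extended by zero for $\xi>N$.

For $\theta\in K_N$ the argument of $(e^{-i\pi/4}Z')^{5/4}$ is at most $15\pi/32$ in absolute value. Its modulus is thus comparable to its real part, which is a positive harmonic function. It follows that
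\begin{equation}\label{eq:Lp}
\int_0^{\xi_1}|Z'|^{5/4}\,d\xi\le C(\xi_1),\qquad\text{uniformly in $\theta$ and $N$}.
\end{equation}
In particular $Z'\in L^1(0,N)$ depends continuously on $\theta$.

Normalize $Z$ by $\phi(N)=0$, and define $\cF\theta\in K_N$ as follows. It starts from the value $0$ at $\xi=N$. As $\xi$ decreases it moves with velocity $\phi|Z'|/\sigma$, except that it rests at $\theta_-$ or $\theta_+$ for as long as this velocity points out of $[\theta_-,\theta_+]$. This is the stop operator applied to $\sigma^{-1}\int_\xi^N\phi|Z'|$, and the stop operator is Lipschitz in the uniform norm \cite{BS}. We have $\sigma|(\cF\theta)'|\le|\phi||Z'|$. By \eqref{eq:Lp}, $\cF:K_N\to K_N$ is continuous and compact, jointly in $(\theta,\lambda,\sigma)$.

\begin{lemma}\label{lem:energy}
Let $\sigma>0$. Let $\theta$ be either a finger, in which case we put $N=\infty$, or a fixed point of $\cF$ with $\theta(0)\ge0$. Then $A<\infty$, $\theta(0)>0$, and on $[0,N)$
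\begin{equation}\label{eq:energy}
I\le\sin\theta,\qquad|\phi|\le3\sqrt\sigma .
\end{equation}
\end{lemma}

\begin{proof}
The integral $\int_0^\xi q\,d\theta$ has a finite limit as $\xi\to\infty$. For a fixed point this is clear. For a finger, \eqref{eq:phis} and \eqref{eq:dyn} give $q\,d\theta=d(\sin\theta-\phi^2/2\sigma)$. By \eqref{eq:green}, $Q'$ therefore has a limit, which must be zero because $Q$ converges. Thus $A<\infty$ and $I(N)=0$.

Let $\cE=\sin\theta-I$. Then $\cE(N)=0$ and $\cE_s=-\phi_s\theta_s$. Consider a component $(\xi_a,\xi_b)$ of $\{\phi\ne0\}\cap(0,N)$, so that $\phi(\xi_b)=0$. On it $\theta$ and $I$ are monotone. There is $\xi_c\in[\xi_a,\xi_b]$ such that \eqref{eq:dyn} holds on $(\xi_c,\xi_b)$ and $\theta$ rests at $\theta_-$ or $\theta_+$ on $(\xi_a,\xi_c)$. For a finger, $\xi_c=\xi_a$. Therefore
\[
\cE=\cE(\xi_b)+\frac{\phi^2}{2\sigma}\quad\text{on }[\xi_c,\xi_b],\qquad \cE=\cE(\xi_c)\quad\text{on }[\xi_a,\xi_c].
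\]
Also $\cE_s=0$ almost everywhere on $\{\phi=0\}$. Summing over the components, we find that $\cE\ge0$ everywhere, and that at each zero of $\phi$
\[
\cE\le\cE(0)=\sin\theta(0)-A\le1 .
\]
If $\theta(0)=0$, then $A=0$ and $\theta\equiv0$. In that case $\phi=\lambda(N-\xi)$ and $\cF\theta\neq0$, which is absurd.

At the zeros of $\phi$ we have $I=\sin\theta-\cE\ge-2$, and $I(0)=A\ge0$. Since $I$ is monotone on each component, $I\ge-2$ everywhere. Hence $\cE\le3$, and $\phi^2\le6\sigma$ on $[\xi_c,\xi_b]$.

It remains to bound $\phi$ on $(\xi_a,\xi_c)$. If $\theta=\theta_+$ there, then $\phi>0$ and $\phi_s=q-\cos\theta_+>0$, so $0<\phi\le\phi(\xi_c)$. If $\theta=\theta_-$ there, then $\phi<0$. In this case $\xi_a>0$, so $\phi(\xi_a)=0$. The harmonic function $\theta$ attains its minimum on this interval, so Hopf's lemma and \eqref{eq:CR} give $q_\xi<0$. By \eqref{eq:phis}, $\phi$ is concave in $s$, and therefore $\phi(\xi_c)\le\phi<0$.
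\end{proof}

\subsection{Solutions with a corner}

\begin{definition}
A \emph{relaxed finger} is a function $\theta\in W^{1,5/4}_{\rm loc}([0,\infty))$ with values in $[\theta_-,\theta_+]$ and $\theta(0)\ge0$, together with a choice of the constant in $Z$, such that:
\begin{itemize}
\item $A<\infty$, and \eqref{eq:energy} holds on $[0,\infty)$;
\item $\sigma|\theta_s|\le|\phi|$ almost everywhere, and $\sigma\theta_s=-\phi$ wherever $\theta_-<\theta<\theta_+$.
\end{itemize}
\end{definition}

\begin{prop}\label{prop:continuum}
Let $\beta>0$ and $0<\lambda_1<\lambda_2<1$. There is a set of relaxed fingers with $\sigma=\lambda\beta$ whose widths fill $[\lambda_1,\lambda_2]$ and which is connected for the locally uniform convergence of $(\lambda,\theta)$.
\end{prop}

\begin{proof}
We use the fixed point index of compact maps on the closed convex set $K_N$ \cite{Am}. Let $\mathcal U=\{\theta\in K_N:\theta(0)>0\}$. By Lemma \ref{lem:energy}, $\cF$ has no fixed point on the relative boundary of $\mathcal U$, for any $\lambda$ and $\sigma$.

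Fix $N$ and $\lambda$ and let $\sigma\to\infty$. The fixed points tend to zero uniformly, so $Z'\to1$ in $L^1(0,N)$ and $\sigma\theta(0)\to\lambda N^2/2$. For large $\sigma$ all fixed points thus lie in $\mathcal U$, and the index on $\mathcal U$ equals $1$. By homotopy invariance it equals $1$ for all $\lambda$ and $\sigma$. The Leray--Schauder continuation principle gives a compact connected set $\mathcal C_N\subset[\lambda_1,\lambda_2]\times\mathcal U$ of fixed points, with $\sigma=\lambda\beta$, which projects onto $[\lambda_1,\lambda_2]$.

By \eqref{eq:Lp} and \eqref{eq:energy}, these fixed points are bounded in $W^{1,5/4}_{\rm loc}$ uniformly in $N$. A subsequence of the $\mathcal C_N$ therefore converges in the Hausdorff distance, and the limit is connected and projects onto $[\lambda_1,\lambda_2]$.

Consider a sequence of fixed points converging to an element of the limit. Then $Z'$ converges in $L^1_{\rm loc}$, and $\phi$ converges locally uniformly along a subsequence. Moreover $q$ converges locally uniformly on $(0,\infty)$, $\theta_\xi$ converges weakly, and $|q\theta_\xi|\le3\sigma^{-1/2}$. Hence $\int_0^\xi q\,d\theta$ converges. Since $A$ is lower semicontinuous, the limit is a relaxed finger.
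\end{proof}

\subsection{Convergence to the Saffman--Taylor profile}

\begin{lemma}\label{lem:max}
Every finger and every relaxed finger satisfies $|\Re(Z-Z_0)|\le3\sqrt\sigma$ in $S$.
\end{lemma}

\begin{proof}
The function $\Re(Z-Z_0)=\phi_0-\phi$ is bounded as $\xi\to-\infty$, and $\Im(Z-Z_0)=0$ on the axis and the wall. So it extends to a harmonic function in $\Re\omega>0$, whose boundary values are bounded by $3\sqrt\sigma$.

For a finger it is $o(\xi)$ as $\xi\to+\infty$. For a relaxed finger, split the integral in \eqref{eq:Z} at $t=\xi\pm1$. The bounds $\theta\ge-\pi/8$ and $\theta_+-\theta_-=3\pi/4$ give $|Z'|\le C\eta^{-3/4}(1+e^\xi)^{1/8}$. In both cases the growth is $O(|\omega|^{1/4})$. By the Phragm\'en--Lindel\"of principle, the function is the Poisson integral of its boundary values.
\end{proof}

\begin{prop}\label{prop:conv}
Consider a sequence of fingers or of relaxed fingers with $\sigma\to0$ and $\lambda\to\lambda_*\in(0,1)$. For every $\xi_1>0$,
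\[
|u-u_0|+|Z-Z_0|\to0\ \text{ uniformly on }\overline S\cap\{\xi\le\xi_1\},\qquad
|\theta-\vartheta|+\sqrt\sigma|\theta_s|\to0\ \text{ uniformly on }[0,\xi_1].
\]
For relaxed fingers, $u-u_0$ and $\theta-\vartheta$ tend to zero uniformly on all of $\overline S$ and $[0,\infty)$, respectively. In particular \eqref{eq:dyn} eventually holds on the whole interface.
\end{prop}

\begin{proof}
\emph{Step 1: strong convergence of the Dirichlet integrals.} Let $f=\sqrt u$ and $f_0=\sqrt{u_0}$. By Lemma \ref{lem:max} and reflection across the wall, $|Z'-Z_0'|\le C\sqrt\sigma/\eta$. The lemma also gives $u-u_0\to0$ locally uniformly in $\Re\omega>0$. Since $|Z_0'|\ge\ell$,
\begin{equation}\label{eq:far}
|f-f_0|\le C\sqrt\sigma/\eta\qquad\text{for }\eta\ge C\sqrt\sigma .
\end{equation}
By \eqref{eq:energy} and \eqref{eq:A0}, $4\|f'\|_{L^2(S)}^2=A\le1=4\|f_0'\|^2_{L^2(S)}$. Moreover $f'-f_0'\rightharpoonup0$, and $f_0'$ converges in $L^2(S)$ as $\lambda\to\lambda_*$. Hence $\|f'-f_0'\|_{L^2(S)}\le\varepsilon_*$ for some positive sequence $\varepsilon_*\to0$.

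\emph{Step 2: good vertical segments.} Put $h=\varepsilon_*\sqrt\sigma$. The mean value inequality and \eqref{eq:far} give
\[
|f'-f_0'|\le C\min(\varepsilon_*/\eta,\ \sqrt\sigma/\eta^2),\qquad\text{so}\qquad\int_h^\pi|f'-f_0'|\,d\eta\le C\varepsilon_*\log\frac1{\varepsilon_*}
\]
for every $\xi$. Thus $f-f_0\to0$ uniformly on $\{\eta\ge h\}$. By the Cauchy--Schwarz inequality, every real interval of length $h$ contains a point $\xi$ with $\int_0^h|f'-f_0'|\,d\eta\le\varepsilon_*$. We call such points \emph{good}. The strip $\{0\le\eta\le h\}$ is covered by boxes $[\xi',\xi'']\times[0,h]$ with $\xi',\xi''$ good and $\xi''-\xi'\le3h$. On the top and the two vertical sides of these boxes, $f-f_0\to0$ uniformly.

We have $Q'=2\Re\int_0^\pi\bar ff'\,d\eta$ and $\sup_\xi\int_0^\pi|f_0'|\,d\eta\le C$. The second formula in \eqref{eq:I} therefore shows that $I-I_0\to0$ uniformly at the good points $\xi>0$. Since $|I_\xi|=\ell|\theta_s|\le3\sigma^{-1/2}$, the convergence is uniform on $[0,\infty)$. Therefore
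\begin{equation}\label{eq:sin}
\sin\theta\ge\sin\vartheta-o(1)\qquad\text{on }[0,\infty).
\end{equation}

\emph{Step 3: the angle.} Let $J=[0,\xi_1+1]$ for fingers and $J=[0,\infty)$ for relaxed fingers. On $J$, the angle $\theta$ stays in a fixed interval of length less than $\pi$. For fingers this follows from \eqref{eq:sin} and continuity.

By \eqref{eq:sin}, $\limsup\sup_{[0,\xi_2]}|\theta-\vartheta|$ tends to zero as $\xi_2\to0$. So fix a small $\xi_2>0$, and consider a box over $J\cap[\xi_2,\infty)$. On its top and vertical sides $|f_0|\ge c$, so $|Z'|\le C$ and $\theta-\vartheta\to0$ there. In particular $|Z(\xi'')-Z(\xi')|\le Ch$.

Because the tangent stays in a fixed convex cone, the arc between these two points has length at most $Ch$. The oscillation of $\theta$ on it is at most $Ch/\sqrt\sigma=C\varepsilon_*$. This proves that $\theta-\vartheta\to0$ uniformly. For relaxed fingers it follows that $\theta_-<\theta<\theta_+$. So \eqref{eq:dyn} holds, and by bootstrapping $\theta$ is smooth on $(0,\infty)$.

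\emph{Step 4: the speed.} By \eqref{eq:CR}, $q$ is subharmonic, and on the bottom of every box $|q_\eta|\le3\sigma^{-1/2}$, except at the tip, where $q=0$. The maximum of $q+4\sigma^{-1/2}\eta$ over a box is therefore attained on the other three sides. This gives $q\le q_0+o(1)$, so $u$ is small near the tip.

Now take a box as in Step 3. By the maximum principle, $\theta=\vartheta_1+o(1)$ in the whole box, for a constant $\vartheta_1$. Let $g=\Re(e^{i\vartheta_1}u)$, which is harmonic and at most $q$. At a point of the bottom where $g_\xi=0$ we have $e^{i\vartheta_1}u_\xi=-ig_\eta$. Since $\Im(e^{i\theta}u_\xi)=-q\theta_\xi$, at such a point
\[
g_\eta\cos(\theta-\vartheta_1)=\ell\theta_s,\qquad\text{so}\qquad|g_\eta|\le6\sigma^{-1/2}.
\]
Hence $g-7\sigma^{-1/2}\eta$ attains its minimum on the other three sides, and $q\ge q_0-o(1)$. This proves the convergence of $u$.

Integrating from the wall, we get $y-y_0\to0$ away from the tip. Near the tip $y$ is increasing along the interface and zero on the axis, so it is small by the maximum principle. With Lemma \ref{lem:max}, this gives $Z-Z_0\to0$. Finally $\sigma\theta_{ss}=\cos\theta-q\to0$ and $\theta$ is bounded, so $\sqrt\sigma\theta_s\to0$ by interpolation.
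\end{proof}

\begin{cor}\label{cor:true}
Let $\lambda$ range in a compact subset of $(0,1)$ and let $\sigma$ be small enough. Then every relaxed finger with $\theta(0)=\pi/2$ is a finger.
\end{cor}

\begin{proof}
By Proposition \ref{prop:conv}, \eqref{eq:dyn} holds, and $c\le q\le C$ for $\xi\ge1$. Thus $\theta$ is Lipschitz on $[1,\infty)$, and $\nabla\theta\in L^2(S\cap\{\xi>1\})$. Since $\theta=0$ on the wall, its trace on $(1,\infty)$ is square integrable. Hence $\theta\to0$ as $\xi\to\infty$. As $\theta_{ss}$ is bounded, also $\theta_s\to0$ and $\phi\to0$.

The Poisson formula in the proof of Lemma \ref{lem:max} now gives $\Re(Z-Z_0)\to0$ as $\xi\to\infty$. Since $\log Z'$ is uniformly H\"older continuous for $\xi\ge2$, we get $u\to1$ uniformly in $\eta$. On the interface $y=\pi-\int_0^\pi\Re Z'\,d\eta$. This tends to $\pi\lambda$, and it is uniformly close to $y_0$ for $\xi\ge1$. On $[0,1]$, $y$ is increasing. So $0<y<\pi$ on the interface.

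The map $Z$ is injective on $\overline S$, because $|\arg(e^{-i\pi/4}Z')|\le3\pi/8$ and $S$ is convex. Reflecting across $y=0$, we obtain a simple $C^2$ curve and a solution of \eqref{eq:finger}. They are smooth by Schauder estimates.
\end{proof}

\section{The interface equation in the complex plane}\label{sec:complex}

Throughout this section we consider a sequence as in Proposition \ref{prop:conv}. Constants may depend on $\lambda_*$. Set
\[
v=1-2u,\qquad v_\infty=2\lambda-1,\qquad b=-ie^{i\theta}\ \text{ on the interface}.
\]
Regard $b$ as a function of $z=Z(\xi)$. Then $dz=ib\,ds$, $b_z=\theta_s$ and $q=ibu$, so \eqref{eq:dyn} becomes
\begin{equation}\label{eq:ode}
2\sigma b_{zz}=v-b^{-2}.
\end{equation}
The coefficient $v$ is holomorphic in the fluid, so we can try to continue $b$ into the fluid as a solution of \eqref{eq:ode}.

\begin{lemma}\label{lem:tip}
Suppose that $b$ has been continued from the tip along a segment of the axis, with $\Re b>0$. Then on this segment $\Im b$ has the sign of $-\cos\theta(0)$, and $|\Im b|$ is nondecreasing away from the tip. If $\theta(0)=\pi/2$, then $b$ is real there.
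\end{lemma}

\begin{proof}
On the axis $v$ is real, so $\sigma(\Im b)_{xx}=|b|^{-4}(\Re b)\Im b$. At the tip $\Im b=-\cos\theta(0)$ and $(\Im b)_x=\Im\theta_s=0$.
\end{proof}

\subsection{The Liouville variable}

We work in $S_1=S\cap\{\xi<\xi_1\}$, with $\xi_1$ large. By \eqref{eq:ST2}, Proposition \ref{prop:conv} and Hurwitz's theorem, $v$ is eventually univalent on any given compact subset of $\Re\omega>0$. So it has a single zero $\omega_*$ in our region, and this zero is real. It lies on the wall if $\lambda>1/2$, on the axis if $\lambda<1/2$, and at $\omega=1$ if $\lambda=1/2$. We can choose $-o(1)\le\arg v\le\pi+o(1)$ in $S_1$, with $\arg v=0$ for $0<\omega<\omega_*$ and $\arg v=\pi$ for $\omega>\omega_*$. Define
\[
T=\sigma^{-1/2}\int v^{3/4}\,dZ .
\]
We fix the constant so that $T$ is real on the axis near the tip and $T_*=T(\omega_*)$ is purely imaginary. Crossing from the axis to the wall at $\xi=-\infty$ adds $i\pi v_\infty^{3/4}/\sqrt\sigma$ to $T$. Therefore
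\begin{equation}\label{eq:H}
T_*=iH,\qquad H=\frac{\pi(2\lambda-1)_+^{3/4}}{\sqrt\sigma}.
\end{equation}

Let $\cW=\{T_*+re^{i\psi}:\ r\ge0,\ 3\pi/4\le\psi\le\pi\}$. The boundary of $S_1$ is mapped as follows.
\begin{itemize}
\item The interface goes to a graph $\Gamma_T=\{\Re T=X(\Im T)\}$. It starts at a real point $R$, and its tangent angle is $3\pi/4-\vartheta/2+o(1)$.
\item If $\lambda>1/2$, the axis goes to $(-\infty,R)$ and the wall goes into $\partial\cW$.
\item If $\lambda\le1/2$, the segment $0<\omega<\omega_*$ goes to $(0,R)$, and the rest of the axis goes to the ray from $0$ with angle $-\pi/4$. The wall goes into the line $\Re T+\Im T=-\sqrt2\,\pi|v_\infty|^{3/4}/\sqrt\sigma$.
\item On the side $\xi=\xi_1$, where $v$ is close to $-1$, $\Im T$ decreases from the interface to the wall. There $\Im T>Y/\sqrt\sigma$, where $Y$ is as large as we wish if $\xi_1$ is large.
\end{itemize}
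The function $T$ has no critical point in $S_1$, so $\Re T$ is monotone along each level curve of $\Im T$. At a positive level, the end of such a curve with larger $\Re T$ is a boundary point at which $\Im T$ increases counterclockwise. Only the interface has such points, one for each level. Hence $T$ is univalent on $\{\Im T>0\}$, and its image contains
\[
\cR=\{0<\Im T<Y/\sqrt\sigma,\ \Re T<X(\Im T)\}\setminus\cW .
\]

By Proposition \ref{prop:conv}, the curve $\sqrt\sigma\,\Gamma_T$ converges in $C^1$ to the corresponding graph $X_0$ of the profile of width $\lambda_*$. The function $X_0$ is concave, and its slope goes from $0$ to $-1$. Let $H_0=\lim\sqrt\sigma H$. Then $X_0(H_0)>0$, because the image for the limit profile contains, or has in its closure, a horizontal segment to the right of $iH_0$.

Fix $\alpha\in(0,1/2)$ with $\alpha H_0<X_0(0)$, and consider the lines
\[
\Lambda_M=\{\Re T=M+\alpha(H-\Im T)\},\qquad M\ge1\text{ fixed}.
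\]
By concavity, $\Lambda_M$ crosses the translated curve $\Gamma_T-3$ exactly once, at a point $P_1$ with $\Im P_1\ge H+c\sigma^{-1/2}$. The part of $\Lambda_M$ with $0\le\Im T\le H$ is at distance at least $c\sigma^{-1/2}$ from $\Gamma_T$. We take $\xi_1$ so large that $Y>\sqrt\sigma\Im P_1+1$. We denote by $\cD_M$ the closed region bounded by $\Lambda_M$, the real axis and $\Gamma_T-3$.

Now put
\[
B=v^{1/2}b,\qquad m=\frac{v_T}{v},\qquad\nu=-m_T-\frac{m^2}4 .
\]
Equation \eqref{eq:ode} becomes
\begin{equation}\label{eq:B}
B_{TT}-\frac m4B_T+\frac\nu2B=\frac12\big(1-B^{-2}\big).
\end{equation}
The function $\log v$ extends by reflection to the double of $\cR$ across the real axis, and its imaginary part is bounded. If $d$ is the distance to the boundary of this double, then
\begin{equation}\label{eq:m}
|m|^2+|m_T|\le Cd^{-2}.
\end{equation}
Near $\Gamma_T$ the oscillation of $v$ on sets of bounded diameter is $o(1)$. So $m$ and $m_T$ also tend to zero at points with $d\ge1$ that stay within a bounded distance of $\Gamma_T$. In $\cD_M$ we have $d\ge1$, $d\ge c\min(|T-T_*|,\operatorname{dist}(T,\Gamma_T))$ and $|T-T_*|\ge cM$. Hence
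\begin{equation}\label{eq:m2}
|m|^2+|\nu|\le C|T-T_*|^{-2}+o(1)\qquad\text{in }\cD_M .
\end{equation}

We next find the limit of $m$ near $T_*$. For $a\in[0,1]$ and $T>0$, define $V(T)>0$ and $m_a(T)$ by
\begin{equation}\label{eq:ma}
T=\int_0^V\frac{t^{3/4}\,dt}{at+1-a},\qquad m_a=\frac{V'}V=aV^{-3/4}+(1-a)V^{-7/4}.
\end{equation}
In particular $m_0(T)=4/(7T)$.

\begin{lemma}\label{lem:inner}
\begin{enumerate}
\item If $H\to0$, then along a subsequence $m$ converges locally uniformly in $\Re T>0$ to the holomorphic extension of some $m_a$.
\item If $H\to\infty$, then $m(T_*+\tau)\to m_0(\tau)$ and $\arg v(T_*+\tau)\to\frac47(\pi+\arg\tau)$, locally uniformly in $-\pi<\arg\tau<3\pi/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use $v$ as a coordinate in a fixed disc $|v|\le r$, with $|2\lambda_*-1|<r<1$. The form $dZ=\ell\,d\zeta/u$ has a simple pole at $\omega=1$, that is, at $v=v_\infty$. So $dZ=\mathsf g(v)\,dv/(v-v_\infty)$ with $\mathsf g$ holomorphic and real on the real axis. By \eqref{eq:ST2},
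\[
\mathsf g(v)=\frac{8\ell\lambda^2}{(1+v)(1-v_\infty v)}+o(1).
\]
Define $\varrho>0$ by $\mathsf g(0)\varrho^{7/4}=\sqrt\sigma(\varrho+|v_\infty|)$. Then $\varrho\to0$ and $\varrho\ge c\sigma^{2/3}$. With $v=\varrho V$ and $V$ in a compact subset of the upper half-plane,
\[
T-T_*=\int_0^V\frac{(1+o(1))\,t^{3/4}}{a t-a'}\,dt,\qquad a=\frac{\varrho}{\varrho+|v_\infty|},\quad a'=\frac{v_\infty}{\varrho+|v_\infty|}.
\]
If $v_\infty\le0$, then $-a'=1-a$. If $v_\infty>0$ and $H\to0$, then $v_\infty=o(\sigma^{2/3})$, so $(a,a')\to(1,0)$. In both cases a subsequence converges to the map in \eqref{eq:ma}. The inverse maps converge on an open subset of the first quadrant, and the first claim follows from \eqref{eq:m} and Vitali's theorem.

If $H\to\infty$, then $v_\infty/\sigma^{2/3}\to\infty$, which forces $\varrho/v_\infty\to0$. So $(a,a')\to(0,1)$ and $T-T_*\to-\frac47V^{7/4}$. This gives the second claim.
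\end{proof}

\subsection{Continuation up to the turning point}

We write $[B]=|B-1|+|B_T|$. A polygonal path $T(t)$, parametrized by arclength, is \emph{admissible} if $\Re T$ is monotone along it and $|d\Re T/dt|\ge\alpha/2$.

\begin{lemma}\label{lem:dich}
There are $\delta_0,c,C>0$, depending only on $\alpha$, with the following property. Let $B$ solve \eqref{eq:B} along an admissible path with $t_0\le t\le t_1$, on which $|m|+|\nu|\le\delta_0$ and $[B]\le\delta_0$. Then
\begin{equation}\label{eq:dich}
[B](t)\le C\sum_{j=0,1}e^{-c|t-t_j|}[B](t_j)+C\int_{t_0}^{t_1}e^{-c|t-t'|}|\nu|\,dt' ,
\end{equation}
where an infinite end contributes nothing to the sum. Two such solutions on a path that is infinite in both directions coincide.
\end{lemma}

\begin{proof}
The functions $Y_\pm=B-1\pm B_T$ satisfy $(Y_\pm)_T=\pm Y_\pm\pm g$, where $|g|\le|\nu|+C\delta_0[B]$. Integrate the equation for $Y_+$ from the end with larger $\Re T$, and the equation for $Y_-$ from the other end. This gives \eqref{eq:dich} with $c=\alpha/2$ and with $|\nu|+C\delta_0[B]$ in place of $|\nu|$. For small $\delta_0$ the extra term can be absorbed, at the price of halving $c$. The difference of two solutions satisfies the same estimate without the source term $\nu$.
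\end{proof}

\begin{prop}\label{prop:cont}
For a large fixed $M$, the function $b$ continues holomorphically to $\cD_M$ and to the region between $\Gamma_T-3$ and $\Gamma_T$. In $\cD_M$,
\begin{equation}\label{eq:Bbound}
[B]\le C|T-T_*|^{-2}+o(1).
\end{equation}
At points whose distance to $\Gamma_T$ is at least a fixed multiple of $\sigma^{-1/2}$, the term $o(1)$ can be omitted.
\end{prop}

\begin{proof}
With $g=\sqrt\sigma\,b_z$, equation \eqref{eq:ode} reads
\[
b_T=v^{-3/4}g,\qquad g_T=\tfrac12v^{-3/4}(v-b^{-2}).
\]
The coefficients are holomorphic in $\cR$ and continuous up to $\Gamma_T$. On $\Gamma_T$, Proposition \ref{prop:conv} gives $v^{1/2}b\to1$ and $g\to0$. So the data are $o(1)$-close to an equilibrium of the system with frozen coefficients. By Picard iteration and Gronwall's inequality, $b$ extends to the points of $\overline\cR$ within distance $5$ of $\Gamma_T$, with $v^{1/2}b\to1$ and $g\to0$ there. In particular $[B]=o(1)$ on $\Gamma_T-3$.

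For $P\in\Gamma_T-3$ below $P_1$, consider the path which goes horizontally from $P$ to $\Lambda_M$, and then along $\Lambda_M$ to $P_1$. It is admissible. As $P$ descends from $P_1$ to $R-3$, these paths start from a single point and sweep $\cD_M$.

Suppose that $B$ has been continued, with $[B]\le\delta_0$, to the region swept so far. By \eqref{eq:dich} and \eqref{eq:m2}, the bound \eqref{eq:Bbound} holds there. If $M$ is large, this gives $[B]\le\delta_0/2$. The local existence theorem for \eqref{eq:B} then continues $B$ to a neighbourhood of uniform size, with $[B]\le\delta_0$. On $\Gamma_T-3$ the continuation agrees with the function already constructed, by the identity theorem. So the sweep can be completed.

The last assertion follows from \eqref{eq:dich} and \eqref{eq:m}, since $|T-T_*|\le C\sigma^{-1/2}$ in $\cD_M$.
\end{proof}

\subsection{The inner equation}

The next lemma expresses that the Stokes constant of the inner equation is not zero.

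\begin{lemma}\label{lem:stokes}
Let $a\in[0,1]$ and $m=m_a$. Equation \eqref{eq:B} has no solution which is holomorphic in a half-plane $\Re T\ge T_0$, is real for real $T$, and satisfies $|B-1|\le C|T|^{-2}$ in that half-plane.
\end{lemma}

\begin{proof}
\emph{Step 1: positivity of the coefficients.} By \eqref{eq:ma},
\[
-\frac{d}{dT}V^{-k}=k\big(aV^{-k-3/4}+(1-a)V^{-k-7/4}\big),\qquad
\nu=m\Big(\frac a2V^{-3/4}+\frac{3(1-a)}2V^{-7/4}\Big).
\]
So the finite positive combinations of negative powers of $V$ form a cone which is invariant under $-d/dT$ and contains $m$ and $\nu$. Its elements are completely monotone and tend to zero at infinity. By Bernstein's theorem, $m$ and $\nu$ are the Laplace transforms of nonnegative measures $\hat m,\hat\nu$ on $[0,\infty)$ with no atom at $0$. Since $\nu$ decays only algebraically, $0$ belongs to the support of $\hat\nu$.

\emph{Step 2: the transformed equation.} Suppose that $B$ exists, and put $W=1-B^{-2}$. For large $\Re T$,
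\[
B-1=\frac W2+\cN,\qquad\cN=\sum_{k\ge2}c_kW^k,\qquad c_k>0,\quad c_2=\frac38 .
\]
Equation \eqref{eq:B} becomes
\[
W-W_{TT}=\nu+2\cN_{TT}-\frac m2B_T+\nu(B-1).
\]
After increasing $T_0$, the function $W$ is holomorphic and $O(|T|^{-2})$ in the half-plane. Its inverse Laplace transform $\hat W(p)$ is therefore real and continuous on $[0,\infty)$, and $|\hat W|\le Ce^{T_0p}$. The series $\hat\cN=\sum c_k\hat W^{*k}$ converges locally uniformly. Put $\hat B=\hat W/2+\hat\cN$. By uniqueness of Laplace transforms,
\begin{equation}\label{eq:borel}
(1-p^2)\hat W=\hat\nu+2p^2\hat\cN+\tfrac12\hat m*(p\hat B)+\hat\nu*\hat B .
\end{equation}

\emph{Step 3: $\hat W\ge0$ on $[0,1]$.} Fix $p_1<1$, and let $\|g\|=\int_0^{p_1}e^{-T_1p}|g|\,dp$. Taking negative parts in \eqref{eq:borel},
\[
(1-p_1^2)\|\hat W_-\|\le2\|\hat\cN_-\|+\big(m(T_1)+\nu(T_1)\big)\|\hat B_-\|,\qquad
\|\hat\cN_-\|\le\|\hat W_-\|\sum_{k\ge2}kc_k\|\hat W\|^{k-1}.
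\]
As $T_1\to\infty$, the quantities $\|\hat W\|$, $m(T_1)$ and $\nu(T_1)$ tend to zero. Hence $\hat W_-=0$ on $[0,p_1]$.

\emph{Step 4: the contradiction.} All the terms on the right of \eqref{eq:borel} are now nonnegative on $[0,1)$. So $(1-p^2)\hat W\ge\hat\nu$ there and, by continuity,
\begin{equation}\label{eq:conv}
(1-p^2)\hat W(p)\ge\tfrac34p^2\,(\hat W*\hat W)(p)\qquad\text{for }0\le p\le1 .
\end{equation}
Let $\mathcal O=\{p\in(0,1):\hat W(p)>0\}$. This set is open, and it accumulates at $0$ by Step 1. By \eqref{eq:conv}, it contains every sum of two of its elements that is less than $1$. Adding repeatedly a very small element to a small interval in $\mathcal O$, we see that $\mathcal O=(0,1)$. Then $(\hat W*\hat W)(1)>0$, which contradicts \eqref{eq:conv} at $p=1$.
\end{proof}

\begin{prop}\label{prop:narrow}
There is no sequence of fingers with $\sigma\to0$, $\lambda\to\lambda_*\in(0,1)$ and $H\to0$.
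\end{prop}

\begin{proof}
For a finger, $B$ is real on the real side of $\cD_M$, by Lemma \ref{lem:tip}. So it extends by reflection. The doubled regions eventually contain every compact subset of $\{\Re T\ge M+1\}$. By \eqref{eq:Bbound} and Lemma \ref{lem:inner}, a subsequence converges to a solution of the kind excluded by Lemma \ref{lem:stokes}.
\end{proof}

\subsection{The sign of the corner angle}

\begin{prop}\label{prop:sign}
There is a universal sign $\varsigma\in\{1,-1\}$ with the following property. Consider a sequence of fingers or relaxed fingers with $\sigma\to0$, $\lambda\to\lambda_*<1$ and $H\to\infty$, along which $\cos(H-\pi/14)$ stays away from zero. Then eventually
\[
\varsigma\,\cos\theta(0)\,\cos\Big(H-\frac\pi{14}\Big)<0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the inner limit.} By \eqref{eq:Bbound} and Lemma \ref{lem:inner}, a subsequence of $B(T_*+\tau)$ converges in the half-plane $\{\Re\tau\ge M-\alpha\Im\tau\}$. The limit $B^+$ solves \eqref{eq:B} with $m=m_0$, and $[B^+]\le C|\tau|^{-2}$.

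This limit does not depend on the sequence, nor on $\alpha$ and $M$. Indeed, two such solutions are both defined and small on the path formed by a real half-line $[M_1,\infty)$, with $M_1$ large, and the ray $\{\Re\tau=M_1-\alpha\Im\tau,\ \Im\tau\ge0\}$, where $\alpha$ is the smaller of the two parameters. They coincide by Lemma \ref{lem:dich}.

For large real $\tau$, the function $\chi=\Im B^+$ tends to zero and solves
\[
\chi''-\frac{m}4\chi'=\Big(\frac{\Re B^+}{|B^+|^4}-\frac\nu2\Big)\chi ,
\]
where the coefficient on the right is positive. If $\chi$ vanished at some large $\tau$, it would vanish from there on, by the maximum principle. Then $B^+$ would extend by reflection to a right half-plane, contradicting Lemma \ref{lem:stokes}. So $\Im B^+(\tau)$ has a constant nonzero sign for large real $\tau$. This sign is $\varsigma$.

\emph{Step 2: a real comparison solution.} Since $H\to\infty$, we have $|m|+|\nu|=o(1)$ on the real half-line $(-\infty,R-3]$. Constants $1\pm o(1)$ are therefore super- and subsolutions of \eqref{eq:B} there. We obtain a real solution $\widetilde B$ with
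\[
\widetilde B(R-3)=\Re B(R-3),\qquad[\widetilde B]=o(1).
\]

Fix a large $M'\ge M$. From now on the constants $C$ do not depend on $M'$. Let $\Delta$ be the closed triangle with apex $T_a=M'+iH$ and base $[M'-\alpha H,\,M'+\alpha H]$. Its right side lies on $\Lambda_{M'}$ and ends at $T_f=M'+\alpha H$. In $\Delta$ we have $d\ge c|T-T_*|\ge cM'$. On its base, $[\widetilde B]\le CH^{-2}$ by \eqref{eq:dich} and \eqref{eq:m}.

Sweep $\Delta$ by the two upper sides of the similar triangles with apex $M'+it$, $0\le t\le H$. These paths are admissible. The argument of Proposition \ref{prop:cont} continues $\widetilde B$ to $\Delta$, with
\begin{equation}\label{eq:Bt}
[\widetilde B]\le C|T-T_*|^{-2}.
\end{equation}
A subsequence of $\widetilde B(T_*+\tau)$ converges on the two rays $\{\Re\tau=M'\pm\alpha\Im\tau,\ \Im\tau\le0\}$, which form an admissible path. The function $\overline{B^+(\bar\tau)}$ is a small solution of the same limit equation on this path. The two coincide by Lemma \ref{lem:dich}. Hence $D=B-\widetilde B$ satisfies
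\begin{equation}\label{eq:Da}
D(T_a)\to2i\,\Im B^+(M')\neq0 .
\end{equation}

\emph{Step 3: transport to the axis.} Follow the real axis from $R-3$ to $T_f$, and then $\Lambda_{M'}$ from $T_f$ to $T_a$. Along this path $\Re T$ decreases. Write $D=v^{1/8}F$. Subtracting the two equations \eqref{eq:B}, we get
\[
F_{TT}=(1+E)F,\qquad|E|\le C\big([B]+[\widetilde B]+|m|^2+|m_T|\big).
\]
On the real part of the path $E=o(1)$. Between $T_f$ and $T_a$ we have $|E|\le C|T-T_*|^{-2}$, by \eqref{eq:m}, \eqref{eq:Bbound} and \eqref{eq:Bt}. So the integral of $|E|$ between these two points is at most $C/M'$. Put $r=(F+F_T)/(F-F_T)$. Then
\begin{equation}\label{eq:ric}
r_T=2r+\frac E2(1+r)^2,\qquad\Big(\log\big(e^T(F-F_T)\big)\Big)_T=-\frac E2(1+r).
\end{equation}

At $T=R-3$ the function $v^{-1/2}D=v^{-3/8}F$ equals $i\Im b$. By Lemma \ref{lem:tip}, the derivative of $|v^{-3/8}F|^2$ with respect to $T$ is nonpositive there. So at that point either $F=0$ or $\Re(F_T/F)\le o(1)$. Since $F\not\equiv0$ by \eqref{eq:Da}, in both cases $|r|\le1+o(1)$.

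As long as $|r|\le2$, the first equation in \eqref{eq:ric} gives $d|r|/dt\le-\alpha|r|+5|E|$ along the path. Hence $|r|\le2$ throughout. The length of the real part of the path tends to infinity, so $r(T_f)=o(1)$. Likewise $|r(T_a)|\le C/M'+o(1)$. Since $2F=(F-F_T)(1+r)$, the second equation in \eqref{eq:ric} yields
\[
e^{T_f}F(T_f)=e^{T_a}F(T_a)\big(1+O(1/M')+o(1)\big).
\]

At $T_f$, both $T$ and $v$ are real and $v>0$. At $T_a$ we have $\Im T=H$, and $\arg v\to4\pi/7$ by Lemma \ref{lem:inner}. Together with \eqref{eq:Da}, this gives
\[
\arg D(T_f)=H+\varsigma\frac\pi2-\frac\pi{14}+O(1/M')+o(1)\pmod{2\pi}.
\]
Since $\widetilde B(T_f)$ is real,
\[
\frac{\Im B(T_f)}{|D(T_f)|}=\varsigma\cos\Big(H-\frac\pi{14}\Big)+O(1/M')+o(1).
\]
Choose $M'$ so large that the first term dominates. By Lemma \ref{lem:tip}, $\Im B(T_f)$ has the sign of $-\cos\theta(0)$. This proves the claim along a subsequence of any subsequence, which is enough.
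\end{proof}

\section{Proof of Theorems \ref{thm:select} and \ref{thm:main}}\label{sec:proof}

For $\lambda\ge1/2$ and $\sigma=\lambda\beta$, formula \eqref{eq:H} reads $H=\pi\,\sn(\lambda,\beta)$. The zeros of $\cos(H-\pi/14)$ are the points $H=\pi(n+4/7)$.

\subsubsection*{Step 1: narrow fingers do not exist}

Take first $\delta=1/4$. If part 1 of Theorem \ref{thm:main} failed for every $c_0$ and $\beta_0$, there would be a sequence of fingers with $\beta\to0$ and $1/4\le\lambda\le1/2+o(\beta^{2/3})$. Then $H\to0$, and a subsequence contradicts Proposition \ref{prop:narrow}. This defines $c_0$. For smaller $\delta$, the widths in $[\delta,1/4]$ have $H=0$. The same proposition excludes them when $\beta$ is small.

\subsubsection*{Step 2: the quantization rule}

Fix $\delta$ and $\varepsilon$. Arguing by contradiction with Proposition \ref{prop:sign}, we find $n_0$ and $\beta_0$ with the following property. Suppose that $\beta<\beta_0$, $\frac12\le\lambda\le1-\delta$, $\sn(\lambda,\beta)\ge n_0$, and that $\sn(\lambda,\beta)$ is at distance at least $\varepsilon$ from $\mathbb Z+4/7$. Then every finger and every relaxed finger of width $\lambda$ satisfies
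\begin{equation}\label{eq:final}
\varsigma\cos\theta(0)\,\cos\Big(\pi\,\sn(\lambda,\beta)-\frac\pi{14}\Big)<0 .
\end{equation}
A finger has $\cos\theta(0)=0$, so it cannot satisfy \eqref{eq:final}. This proves part 2.

\subsubsection*{Step 3: existence}

Let $n_0\le n\le\sn(1-\delta,\beta)-1$. Define $\lambda_n^\pm\in(1/2,1-\delta)$ by $\sn(\lambda_n^\pm,\beta)=n+4/7\pm\varepsilon$. Proposition \ref{prop:continuum} gives a connected set of relaxed fingers whose widths fill $[\lambda_n^-,\lambda_n^+]$. The function $\cos\theta(0)$ is continuous on this set. By \eqref{eq:final}, it has opposite signs over $\lambda_n^-$ and $\lambda_n^+$.

It therefore vanishes at some relaxed finger with $\lambda_n^-<\lambda<\lambda_n^+$, and there $\theta(0)=\pi/2$. After decreasing $\beta_0$, Corollary \ref{cor:true} shows that this is a finger. This proves part 3 and completes the proof of Theorem \ref{thm:main}.

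\subsubsection*{Step 4: the limit profiles}

Part 1 of Theorem \ref{thm:select} follows from Step 1. For part 2, let $\lambda_*\in[1/2,1)$. Apply Step 3 with $\varepsilon=1/4$, $\delta<1-\lambda_*$ and $n=\max(n_0,\lfloor\sn(\lambda_*,\beta)\rfloor)$. The resulting width satisfies $|\sn(\lambda_\beta,\beta)-\sn(\lambda_*,\beta)|\le n_0+1$. Since $\sqrt\beta\,\sn(\cdot,\beta)$ is a continuous, strictly increasing function that does not depend on $\beta$, we get $\lambda_\beta\to\lambda_*$. The shapes converge by Proposition \ref{prop:conv}.

Finally, the lower bound in Corollary \ref{cor:dim} is part 1 of Theorem \ref{thm:main}. The upper bound is part 3 with $\delta=\varepsilon=1/4$ and $n=n_0$. The statement on the speed follows from $U_f=U_g(1-\lambda)/\lambda$. \hfill$\Box$

\end{document}
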